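\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\adj}{adj}

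\title{Forms of affine space and of toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The forms of a toric variety together with its torus are classified by the Galois cohomology of the toric automorphism group. We ask when this classification accounts for every form of the underlying variety. In characteristic zero we determine exactly the surfaces for which it does. We also show that it fails for affine space: for every $n\geq 4$, complex affine $n$-space has infinitely many real forms.
\end{abstract}

\maketitle

\section{Introduction}

A fan $\Sigma$ defines a split toric variety $X_\Sigma$ with torus $\mathbb T$ over any field $k$. Elizondo, Lima-Filho, Sottile, and Teitler~\cite[Theorems 3.2 and 3.4]{ELST} classified the twisted forms of the pair $(X_\Sigma,\mathbb T)$ by the Galois cohomology of $\mathbb T\rtimes\Aut_\Sigma$, where $\Aut_\Sigma$ is the symmetry group of the fan. They made this explicit for surfaces. The torus action is a hypothesis of their classification, and we study whether it can be dropped. That is, we ask if the map
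\begin{equation}\label{Eq:forget}
 H^1(k,\mathbb T\rtimes\Aut_\Sigma)\ \longrightarrow\ H^1(k,\Aut(X_\Sigma))
\end{equation}
is surjective, so that every form of the variety $X_\Sigma$ is again toric. Our fields have characteristic zero.

For surfaces we give a complete answer in Theorem~\ref{Th:surfaces}. The hypothesis can be dropped, over every field, unless $\Sigma$ lies in one of two explicit families of symmetric fans. Each fan in those families has a real form that is not toric.

In higher dimensions the basic case is $X_\Sigma=\A^n$. The left side of~\eqref{Eq:forget} then classifies \'etale algebras of degree $n$, and the underlying variety is always $\A^n_k$. Surjectivity is therefore the well-known question of whether affine space has only the trivial form~\cite{Ka,Kr}. We answer it negatively in Theorem~\ref{Th:affine}:
\begin{quote}
\emph{For every $n\geq4$ there are infinitely many pairwise non-isomorphic real varieties whose complexification is $\A^n_\C$.}
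\end{quote}
For $n\geq 6$ the examples are explicit, and the fundamental group of the real locus can be any cyclic group of odd order. For $n=4,5$ the real locus is not simply connected at infinity. We do not settle the case of $\A^3$, or of affine space over fields that are not formally real.

Duncan~\cite{Du} studied~\eqref{Eq:forget} for smooth projective toric varieties. Their automorphism groups are algebraic, and the map is surjective. Other refinements of~\cite{ELST}, such as Huruguen's work on descent~\cite{Hur} and that of Duncan and Singh on torsors~\cite{DS}, keep the torus. Kambayashi~\cite{Ka} proved that $\A^2$ has no nontrivial separable forms. Forms of $\A^3$ are known to be trivial in the presence of suitable group actions~\cite{DGL,KR}. To our knowledge, no nontrivial form of an affine space was known in characteristic zero.

There are related phenomena for other non-complete varieties. Parimala~\cite{Pa} found quadratic spaces over $\R[x,y]$ that are not extended from $\R$, and Moser-Jauslin~\cite{MJ} found inequivalent forms of a circle action on $\A^4_\R$. Dubouloz, Freudenburg, and Moser-Jauslin~\cite{DFM} and Bot~\cite{Bot} constructed smooth rational affine varieties, other than affine space, with infinitely many real forms. We use affine modifications, as developed by Kaliman and Zaidenberg~\cite{KZ}. The idea of feeding real topology into such a construction goes back to Asanuma~\cite{As}, and the use of the fundamental group at infinity to Ramanujam~\cite{Ra}.

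Our forms of affine space rest on one observation. Conjugation by a reflection reverses the generator of $\pi_1(\SL_2(\R))$, yet over $\C$ it is conjugation by a product of unipotent matrices. We record this in Section~\ref{S:background}, and use it in Section~\ref{S:six} for $n\geq6$ and in Section~\ref{S:four} for $n=4,5$. Section~\ref{S:surfaces} treats surfaces.

\section{Forms, tori, and polynomial automorphisms}\label{S:background}

\subsection{Forms and tori}
Let $K$ be an algebraic closure of $k$ and $\calG=\Gal(K/k)$. A \emph{form} of a $K$-variety $X$ is a $k$-variety $Y$ with $Y_K\simeq X$. When $X$ is quasiprojective, forms correspond to continuous semilinear actions of $\calG$ on $X$. For $k=\R$ such an action is an antiregular involution, or \emph{real structure}, and its fixed set is $Y(\R)$.

We call $Y$ \emph{toric} if a $k$-torus of dimension $\dim Y$ acts faithfully on it. The variety $X_\Sigma$ determines $\Sigma$ up to isomorphism~\cite{Be}, so the toric forms of $X_\Sigma$ are those coming from~\eqref{Eq:forget}. The following argument is standard; compare~\cite{Du}.

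\begin{proposition}\label{P:constant}
Let $\overline Y$ be a form of a toric variety with only constant regular functions. Let $Y\subset\overline Y$ be an open $k$-subvariety such that $Y_K$ is stable under the torus. Then $Y$ is toric.
\end{proposition}

\begin{proof}
The homogeneous coordinate ring~\cite{Cox} of $\overline Y_K$ has finite-dimensional graded pieces, so its automorphisms permuting those pieces form a linear algebraic group. Automorphisms of $\overline Y_K$, including semilinear ones, lift to this ring. Hence $\Aut(\overline Y_K)$ is a linear algebraic group defined over $k$, and so is the stabilizer of $Y_K$. This stabilizer has rank $\dim Y$, and it contains a maximal torus defined over $k$.
\end{proof}

\subsection{A polynomial commutator}
Let $d=\operatorname{diag}(1,-1)$, and write $R_\theta$ for rotation of $\R^2$ by the angle $\theta$.

\begin{lemma}\label{L:kappa}
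There is a polynomial map $\kappa\colon M_2(\C)\to\SL_2(\C)$ such that
\[
 \kappa(w)\ =\ w\,d\,w^{-1}d^{-1}\qquad\text{whenever }\det w=-1\,.
\]
In particular, the restriction of $\kappa$ to $\{\det w=-1\}$ is defined over $\R$, and $\kappa(R_\theta d)=R_{2\theta}$.
\end{lemma}

\begin{proof}
Write $d'=\operatorname{diag}(i,-i)\in\SL_2(\C)$ as a product of elementary matrices $1+n_j$. Set
\[
 \kappa(w)\ :=\ \prod_j\bigl(1-w\,n_j\adj(w)\bigr)\cdot (d')^{-1}\,.
\]
For every $w$, the matrix $w\,n_j\adj(w)$ has trace and determinant zero, so each factor has determinant $1$. If $\det w=-1$, then $\adj(w)=-w^{-1}$, and $\kappa(w)=wd'w^{-1}(d')^{-1}=wdw^{-1}d^{-1}$.
\end{proof}

\subsection{Approximation}
Section~\ref{S:four} needs a real version of the approximation theorem of Anders\'en and Lempert~\cite{An,AL}. We include the usual proof.

\begin{lemma}\label{L:approx}
Let $\Psi$ be an orientation-preserving diffeomorphism of $\R^r$, $r\geq2$. On any compact set, the first $r{-}1$ components of $\Psi$ are a $C^1$-limit of the first $r{-}1$ components of real polynomial automorphisms.
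\end{lemma}

\begin{proof}
Let $J$ be the Jacobian determinant of $\Psi^{-1}$. Following $\Psi$ by $(y,t)\mapsto(y,\int_0^tJ(y,s)\,ds)$ makes it a volume-preserving embedding and changes only its last component. After an affine change we may assume that $\Psi(0)=0$ and $D\Psi(0)=1$.

The embeddings $\Psi(tx)/t$ for $0\leq t\leq1$ join the identity to $\Psi$. They are generated by divergence-free vector fields on contractible domains. Approximating their potentials, we may approximate these by divergence-free polynomial fields. By~\cite{An}, such a field is a finite sum of fields $P(\lambda(x))v$, with $P$ a polynomial, $\lambda$ linear, and $\lambda(v)=0$. This holds over $\R$ because the real pairs $(\lambda,v)$ are Zariski dense among the complex ones. The flows $x\mapsto x+tP(\lambda(x))v$ are polynomial automorphisms. Composing them over short time steps gives the approximation.
\end{proof}

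\section{Real forms of affine space}\label{S:six}

\begin{theorem}\label{Th:affine}
For every $n\geq4$, the variety $\A^n_\C$ has infinitely many real forms with pairwise non-homeomorphic real loci.
\end{theorem}

We prove the cases $n=4,5$ in Section~\ref{S:four}. The cases $n\geq6$ follow from the next result by taking products with $\A^{n-6}_\R$.

Let $V\simeq\A^3$ be the space of $2\times2$ matrices of trace zero. Set $q=-\det$ and $Q=\{q=1\}\subset V$. For $m\in\Z$, define
\[
 \alpha_m\colon Q\to Q\,,\qquad \alpha_m(z)\ :=\ \kappa(z)^m\,z\,\kappa(z)^{-m}\,.
\]
This is a real morphism by Lemma~\ref{L:kappa}. Write $(x,z)$ for a point of $V\times V$, and let $I_m\subset\R[V\times V]$ be the ideal of the graph
\[
 Z_m\ :=\ \{(\alpha_m(z),z)\mid z\in Q\}\,.
\]
It contains $f:=q(x)-1$. Our varieties are the affine modifications
\[
 Y_m\ :=\ \Spec\,\R[V\times V][I_m/f]\,.
\]

\begin{theorem}\label{Th:six}
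The variety $Y_m$ is a real form of $\A^6_\C$. Its real locus is connected, with fundamental group $\Z/(4m+1)\Z$.
\end{theorem}

\begin{proof}
The ideal $I_0$ is generated by $f$ and the three coordinates of $z-x$. Thus the coordinate ring of $Y_0$ is the polynomial ring in the coordinates of $x$ and of $(z-x)/f$, and $Y_0=\A^6_\R$. Since $\kappa$ is defined on all of $V_\C$, the map
\[
 (x,z)\ \longmapsto\ \bigl(\kappa(z)^m\,x\,\kappa(z)^{-m},\ z\bigr)
\]
is an automorphism of $(V\times V)_\C$. It preserves $f$ and carries $Z_0$ onto $Z_m$. Hence $Y_{m,\C}\simeq Y_{0,\C}=\A^6_\C$.

Let $E=\{f=0\}\subset Y_m$. We have $Y_m\smallsetminus E=(V\smallsetminus Q)\times V$, and $E\to Z_m$ is a torsor under the normal bundle of $Z_m$ in $Q\times V$. In particular, $z\colon E(\R)\to Q(\R)$ is a homotopy equivalence. The function $f$ has no critical points on $E$, as one checks on $Y_0$. So $Y_m(\R)$ is the union of two manifolds $M_\pm=\{\pm f\geq0\}$ with common boundary $E(\R)$. Each is homotopy equivalent to its interior.

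The form $q$ has signature $(2,1)$. The region $\{q<1\}$ is star-shaped, so $M_-$ is contractible. Both $Q(\R)$ and $\{q\geq1\}$ deformation retract onto the circle of reflections $R_\theta d$. The projection $x\colon M_+\to\{q\geq1\}$ is a homotopy equivalence, since it is one on interiors. Under these equivalences, the inclusion $E(\R)\subset M_+$ becomes $\alpha_m$. Now
\[
 \alpha_m(R_\theta d)\ =\ R_{2m\theta}R_\theta\,d\,R_{-2m\theta}\ =\ R_{(4m+1)\theta}\,d\,,
\]
so $\alpha_m$ has degree $4m+1$. Van Kampen's theorem completes the proof.
\end{proof}

A pair $(X_\Sigma,\mathbb T)$ has only finitely many real forms, by~\cite[Theorem 3.4]{ELST}. Thus~\eqref{Eq:forget} fails to be surjective for every toric variety after stabilization.

\begin{cor}
For every fan $\Sigma$, the variety $X_\Sigma\times\A^6$ has infinitely many real forms.
\end{cor}

\begin{proof}
For $m\geq0$, the torsion subgroups of $H_1(X_\Sigma(\R)\times Y_m(\R),\Z)$ have distinct orders.
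\end{proof}

\begin{rem}
Suppose that $\delta\in k$ is negative in some ordering of $k$. Replacing $d$ by $\operatorname{diag}(1,\delta)$ and $d'$ by $d/\sqrt\delta$ gives $k$-forms $Y_m$ of $\A^6$ that split over $k(\sqrt\delta)$. For $m\neq0$, no product $Y_m\times\A^r$ is an affine space over $k$. Indeed, the existence of $6+r$ generators of its coordinate ring, with all degrees bounded, is a first-order condition on $\delta$. If it held in $k$, it would hold in the real closure, and so for some negative real $\delta$, by Tarski's principle. The proof above excludes this, since the degree of $\alpha_m$ does not depend on $\delta<0$.
\hfill\qed
\end{rem}

\section{Dimensions four and five}\label{S:four}

Let $n\in\{4,5\}$ and $B=\A^{n-2}_\R$. If $n=4$, give $B$ coordinates $(x_1,b)$ and set $a=x_1$. If $n=5$, give $B$ coordinates $(x_1,x_2,b)$ and set $a=x_1^2+x_2^2-1$. Let
\[
 \Lambda\ :=\ \{a=b=0\}\subset B\qquad\text{and}\qquad S\ :=\ \Lambda(\R)\,,
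\]
so that $S$ is a point or a circle. On $B(\R)\smallsetminus S$, write $a+ib=re^{i\theta}$.

We will construct a map $\A^n\to B$ whose general fiber is a plane. Rotating the fibers as we go around $S$ will give a real form of $\A^n$, which we detect by a covering space at infinity.

\subsection{Twisting a family of planes}

\begin{proposition}\label{P:twist}
Let $\pi\colon\A^n_\R\to B$ be a morphism and $h\in\R[B]$. Suppose that $\pi^{-1}(B_h)\simeq B_h\times\A^2$ over $B_h=\{h\neq0\}$, and that $\Lambda\cap\{h=0\}$ is finite with no real points. Let $D\subset B_h(\R)$ be a closed tubular neighborhood of $S$. Then for each $m\in\Z$ there is a real form of $\A^n_\C$ whose real locus is obtained from $\R^n\smallsetminus\pi^{-1}(S)$ by gluing in $D\times\R^2$ along
\begin{equation}\label{Eq:glue}
 (y,v)\ \longmapsto\ (y,R_{-4m\theta(y)}v)\,,\qquad y\in D\smallsetminus S\,.
\end{equation}
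\end{proposition}

\begin{proof}
\noindent{\bf Step 1: Matrices that act on $\A^n$.}
Choose fiber coordinates $\xi,\eta$ over $B_h$ that are polynomials on $\A^n$. For some $N\geq1$, every coordinate of $\A^n$ has the form $P_j(\xi,\eta)/h^N$ with $P_j\in\R[B][\xi,\eta]$. If $\gamma=1+h^N\gamma_1$ is a $2\times2$ matrix, then
\[
 \bigl(P_j(\gamma(\xi,\eta))-P_j(\xi,\eta)\bigr)/h^N
\]
is a polynomial over $\R[B]$ in $\xi$, $\eta$, and the entries of $\gamma_1$. So the linear action of $\gamma$ on the fibers extends over $\Gamma:=\{h=0\}$. If $\gamma$ is invertible, its inverse has the same form. Thus elements of $\SL_2(\C[B])$ congruent to $1$ modulo $h^N$ act on $\A^n_\C$ by automorphisms. Similarly, if $\gamma_1$ is continuous on an open subset of $B(\R)$ and $\gamma$ is invertible there, then $\gamma$ is a homeomorphism of the part of $\C^n$ lying over that subset.

\smallskip\noindent{\bf Step 2: The real structure.}
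The ring $\R[B]/(a,b,h^N)$ is Artinian and all its residue fields are $\C$, so it contains a square root of $-1$. Hence there are $f,a',b'\in\R[B]$ with
\[
 e\ :=\ aa'+bb'\ \equiv\ 1+f^2 \pmod{h^N}\,.
\]
Set
\[
 z=\begin{pmatrix}a&-b'\\ b&a'\end{pmatrix},\qquad
 F=\begin{pmatrix}f&1\\1&0\end{pmatrix},\qquad
 w=f\cdot1+zF\adj(z)\,.
\]
Then $\det w=f^2+ef^2-e^2\equiv-1$ modulo $h^N$. By Lemma~\ref{L:kappa}, the matrix $\widetilde g:=\kappa(w)^m\in\SL_2(\C[B])$ is congruent modulo $h^N$ to a matrix $g$ with entries in $\R[B]$. Let $\sigma$ be the usual conjugation on $\A^n_\C$. The involution $\sigma':=\widetilde g^{\,-1}\sigma\,\widetilde g$, defined over $B_h$, equals $\widetilde g^{\,-1}\overline{\widetilde g}\,\sigma$. As $\widetilde g^{\,-1}\overline{\widetilde g}\equiv1$ modulo $h^N$, Step~1 shows that $\sigma'$ is a real structure on all of $\A^n_\C$.

\smallskip\noindent{\bf Step 3: The real locus.}
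On $\Gamma(\R)$, the matrix $z$ has positive determinant and first column $(a,b)$, so it is homotopic to $R_\theta$ in $\GL_2(\R)$. There we have $w=z(f+eF)z^{-1}$. The middle factor has determinant $-1$ and depends only on $f\in\R$, so it is homotopic to $d$. Thus $w$ is homotopic to $R_{2\theta}d$, and $g$ is homotopic to $R_{4m\theta}$.

By homotopy extension, there is a continuous map $g_0\colon B(\R)\smallsetminus S\to\GL_2(\R)$ equal to $g$ near $\Gamma(\R)$ and to $R_{4m\theta}$ on $D\smallsetminus S$. By Step~1, $\gamma=\widetilde g^{\,-1}g_0$ is a homeomorphism over $B(\R)\smallsetminus S$, and it satisfies $\sigma'\gamma=\gamma\sigma$. So $\gamma$ identifies $\R^n\smallsetminus\pi^{-1}(S)$ with the fixed set of $\sigma'$ over $B(\R)\smallsetminus S$. Over $D$, the fixed set is identified with $D\times\R^2$ by $\widetilde g^{\,-1}$. The transition map is $g_0^{-1}$, which is~\eqref{Eq:glue}.
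\end{proof}

\subsection{A tangle}\label{S:tangle}

Draw the rectangle $0\leq c\leq7$, $|a|\leq\frac12$ with $c$ horizontal. The first string of our tangle is the segment $a=0$, oriented by increasing $c$. The second is an embedded arc with both ends on the top side, which crosses the first at $c=4,5,6,1,2,3$, in that order. It passes over the first string at even $c$ and under it at odd $c$. All six crossings have the same sign.

The undercrossings cut each string into four arcs. Label these $g_0,g_1,g_2,g_3$ in order, using the same labels on both strings. Each string passes under arcs labeled $g_2$, $g_0$, $g_1$, in that order. With meridians suitably oriented, the Wirtinger relations are therefore
\[
 g_1=g_2^{-1}g_0g_2\,,\qquad g_2=g_0^{-1}g_1g_0\,,\qquad g_3=g_1^{-1}g_2g_1\,.
\]
Let $p\in\{5,7\}$ and $G=\PSL_2(\mathbb F_p)$. The elements $\sx=(\begin{smallmatrix}1&1\\0&1\end{smallmatrix})$ and $\sy=(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix})$ generate $G$ and satisfy $\sx\sy\sx=\sy\sx\sy$. So the relations hold for
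\begin{equation}\label{Eq:color}
 g_0=g_3=\sx\,,\qquad g_1=\sy\,,\qquad g_2=\sx^{-1}\sy\sx\,.
\end{equation}
This maps the group of the tangle onto $G$. On the four-punctured boundary sphere it agrees with the abelian representation sending every meridian to $\sx$. It therefore extends however the strings are continued outside, in the spirit of Krebes's obstruction to embedding tangles~\cite{Kre}.

A parallel of either string, closed up above the diagram, represents $g_2g_0g_1$. Under~\eqref{Eq:color} this is $\sx^{-1}\sy\sx^2\sy=\sx^{-3}$, and under the abelian representation it is $\sx^3$. Hence
\begin{equation}\label{Eq:six}
 \text{the two holonomies along either string differ by }\sx^{-6}\,.
\end{equation}
Changing the parallel multiplies both by the same power of $\sx$.

We now realize this tangle algebraically. Let $W=B\times\A^1$ with last coordinate $c$, and $L=\Lambda\times\A^1$. For large $T$, the set
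\[
 \calK\ :=\ \{\,|a|\leq\tfrac12,\ |b|\leq T,\ 0\leq c\leq7\,\}\ \subset\ W(\R)
\]
is the product of a box with $S$. We regard $b$ as the height above the diagram.

\begin{lemma}\label{L:position}
There is a morphism $\varphi\colon W\to B$, given by $n{-}2$ components of a real automorphism of $W$, and a polynomial $h\in\R[B]$ with the following properties.
\begin{enumerate}[\rm (1)]
\item The polynomial $h$ vanishes on $\varphi(L)$, and $\Lambda\cap\{h=0\}$ is finite with no real points.
\item Up to a small isotopy, $L$ and $L':=\varphi^{-1}(\Lambda)$ meet $\calK$ in the products with $S$ of the first and second string. Also, $b\circ\varphi>0$ on the face $b=T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0=\{b=0\}\subset W$, which contains $L$. Choose a compactly supported diffeomorphism of the half-plane $\{(a,c)\mid a>-1\}$ under which the preimage of the line $a=0$ meets the rectangle exactly in the projection of the second string. It gives a diffeomorphism of $W_0(\R)$: extend it by the identity if $n=4$, and rotate it about the $c$-axis if $n=5$.

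By Lemma~\ref{L:approx}, we may approximate its $x$-components near $\calK\cap W_0(\R)$ by a map $\psi\colon W_0\to\A^{n-3}$ that is part of a polynomial automorphism. Set
\[
 \varphi\ :=\ (\psi,\ b-P)\,,\qquad\text{where}\quad P=\prod_{j=1}^6(2c-2j+1)\,.
\]
Since $P$ is positive at $c=2,4,6$ and negative at $c=1,3,5$, statement~(2) holds. The real zeros of $P$ on $L$ lie inside $\calK$ and away from the crossings, so $L(\R)\cap L'(\R)=\emptyset$. These properties persist if we add a small linear function on $W_0$ to $P$, or a small constant vector to $\varphi$.

The map $\psi|_L$ is a local diffeomorphism at the crossings, so it is generically finite. By the primitive element theorem, a general linear perturbation of $P$ makes $\varphi|_L$ birational onto a hypersurface $\Gamma=\{h=0\}$. It is an isomorphism over the complement of a closed set $\Gamma'\subset\Gamma$ of dimension at most $n-4$. We have $\dim\Lambda+\dim\Gamma'\leq2n-8<\dim B$. So after a general small translation of $\varphi$, the set $\Gamma'$ misses $\Lambda$.

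A real point of $\Lambda\cap\Gamma$ would now lift to $L(\R)\cap L'(\R)$, so there is none. Since $\Lambda$ is irreducible of dimension at most one and has real points, $\Lambda\cap\Gamma$ is finite.
\end{proof}

\subsection{A covering at infinity}

\begin{proof}[Proof of Theorem~$\ref{Th:affine}$ for $n=4,5$]
Write $\A^n=B\times\A^2$ with last coordinates $u,v$, and define
\[
 \rho\colon\A^n\to W\,,\qquad \rho(y,u,v)\ =\ (y,\ au+bv)\,.
\]
Over $W\smallsetminus L$ this is a $\G_a$-torsor. It is trivial over the affine variety $\varphi^{-1}(B_h)\simeq B_h\times\A^1$, which misses $L$. So Proposition~\ref{P:twist} applies to $\pi=\varphi\circ\rho$. Take $D$ small, and let $M_m$ be the resulting real locus. It is the union of
\[
 M^\circ\ :=\ \R^n\smallsetminus\rho^{-1}(L\cup L')
\]
and two disjoint closed submanifolds of codimension two. These are $\Pi=\{a=b=0\}$ and the core $\Pi'=S\times\R^2$ of the piece glued in.

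\smallskip\noindent{\bf Step 1: Coordinates on $M^\circ$.}
Choose $\epsilon<\frac14$ so that $r>2\epsilon$ on $L'\cap\calK$. On $\R^n\smallsetminus\Pi$ replace $(u,v)$ by
\[
 (\tilde c,\tilde e)\ :=\ \max(1,\epsilon/r)\cdot(au+bv,\ av-bu)\,.
\]
For $r\geq\epsilon$ we have $(y,\tilde c)=\rho(y,u,v)$. For $r\leq\epsilon$ we have
\begin{equation}\label{Eq:rot}
 (\tilde c,\tilde e)\ =\ \epsilon\,R_{-\theta}(u,v)\,.
\end{equation}
The change from $c$ to $\tilde c$ only stretches the punctured tube $0<r<\epsilon$ away from $c=0$. It moves no point into $\calK$ from outside, and it fixes $L'\cap\calK$. Thus $M^\circ=\Omega\times\R$ with last coordinate $\tilde e$, where $\Omega\subset W(\R)$ is the complement of $L$ and of the stretched copy of $L'$. The set $\Omega\cap\calK$ is the product of the tangle complement with $S$.

Let $C=(\Omega\cap\calK)\times[-1,1]$. Since~\eqref{Eq:glue} and~\eqref{Eq:rot} are given by rotations, $C$ has compact closure in $M_m$. For the same reason, the slices $(\Omega\cap\calK)\times\{\tilde e\}$ leave every compact subset of $M_m$ as $\tilde e\to\infty$.

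\smallskip\noindent{\bf Step 2: A principal bundle.}
A loop in $\Omega$, with the stretching undone, has winding numbers under $a+ib$ and under $(a+ib)\circ\varphi$. With suitable signs, their sum $\nu$ equals $1$ on the meridians of both strings. Let $\calP_0$ be the principal $G$-bundle on $\Omega$ with holonomy $\sx^\nu$.

Let $\calP_1$ be the bundle on $\Omega\cap\calK$ given by~\eqref{Eq:color}, with trivial holonomy along $S$. Both winding numbers vanish on the face $b=T$, so $\calP_0$ also has trivial holonomy along $S$. Hence the two bundles agree on $\Omega\cap\partial\calK$, and we extend $\calP_1$ by $\calP_0$ to all of $\Omega$. Define a bundle $\calP$ on $M^\circ\smallsetminus C$ by using $\calP_1$ where $\tilde e>1$ and $\calP_0$ elsewhere. This is consistent because they agree outside $\calK$.

\smallskip\noindent{\bf Step 3: Extension across $\Pi$ and $\Pi'$.}
Consider a small loop around $\Pi$ at a point where $|(u,v)|$ is large. By~\eqref{Eq:rot} it is homotopic in $M^\circ\smallsetminus C$ to $\mu\lambda^{-1}$. Here $\mu$ goes once around $L$ with $(\tilde c,\tilde e)$ fixed, and $\lambda$ is a large circle in a $(\tilde c,\tilde e)$-plane.

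The circle $\lambda$ bounds a disc in $M^\circ$, so its holonomy in $\calP_0$ is trivial. That disc meets $C$ in a rectangle, and we may shrink $\lambda$ to a loop just outside the rectangle. This loop runs once along the first string with $\tilde e>1$, and otherwise stays where $\calP=\calP_0$. By~\eqref{Eq:six}, its holonomy in $\calP$ is $\sx^{\pm6}$. Up to inversion, the small loop thus has holonomy $\sx^{1\pm6}$, with a sign that does not depend on $p$. Choose $p\in\{5,7\}$ to make this trivial.

The same argument applies to $\Pi'$. A fiber of $\pi$ over $D\smallsetminus S$ is a plane in $M^\circ$ that meets $C$ in a rectangle along the second string. A large circle in it has holonomy $\sx^{\pm6}$. By~\eqref{Eq:glue}, a small loop around a distant point of $\Pi'$ has holonomy $\sx^{1\pm24m}$, up to inversion. Since $24$ is prime to $p$, we may choose $m$ to make this trivial.

With these choices, $\calP$ extends to the complement of a compact subset of $M_m$. It is nontrivial on every neighborhood of infinity, as its holonomy on each slice $(\Omega\cap\calK)\times\{\tilde e\}$ with $\tilde e>1$ is all of $G$. But $\R^n$ has arbitrarily small simply connected neighborhoods of infinity. So $M_m$ is not homeomorphic to $\R^n$.

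\smallskip\noindent{\bf Step 4: Infinitely many forms.}
Repeat the construction with $j$ copies of the box placed side by side over $0\leq c\leq7j$, taking for $P$ the product of the $j$ translates. Using~\eqref{Eq:color} in one box at a time gives $j$ bundles on the same $M_m$. Each has nonabelian holonomy over only its own box, so they are distinct on every neighborhood of infinity. A real affine variety is, outside a compact set, the product of a compact polyhedron with a ray, so it carries only finitely many germs of $G$-bundles at infinity. As $j$ is arbitrary, we obtain infinitely many homeomorphism types.
\end{proof}

\section{Forms of toric surfaces}\label{S:surfaces}

Let $\Sigma$ be a fan in $\Z^2$ and $X=X_{\Sigma,K}$. This surface is quasiprojective, so every continuous semilinear action of $\calG$ defines a form.

\subsection{Exceptional fans}
Suppose that the convex hull of $\Sigma$ is a half-plane or a pointed two-dimensional cone. Its two boundary rays belong to $\Sigma$, and we call the other rays \emph{inner}. We say that $\Sigma$ is \emph{symmetric} if a reflection in $\Aut_\Sigma$ exchanges the boundary rays. The surface $X$ is obtained by deleting some fixed points from the toric surface with the same rays and convex support. The fixed points on the two boundary divisors are the \emph{corners}.

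\smallskip\noindent{\it The half-plane case.}
Take the boundary rays to be $(\pm1,0)$, with coordinates $z,t$ on the torus, so that $H^0(X,\mathcal O)=K[t]$. The inner rays pass through points $(s,1)$. Let $s_+$ be the largest such $s$. Set $j_+=\lceil s_+\rceil$ if the corner between $(1,0)$ and $(s_+,1)$ lies in $X$, and $j_+=\lfloor s_+\rfloor+1$ otherwise. Define $j_-$ symmetrically from the smallest $s$.

We regard $J=[j_-,j_+]$ as a path in the tree of $\PGL_2$ at $t=0$~\cite[II.1]{Se}, where $s$ is the monomial valuation with $v(z)=s$ and $v(t)=1$. Recall that vertices of this tree are smooth models of the generic fiber near $t=0$. Paths of length $r$ from a vertex are sections of that model modulo $t^r$. Let $\Theta$ be the group of birational maps $(z,t)\mapsto(\gamma(t)z,ct)$ with $\gamma\in\PGL_2(K[t^{\pm1}])$ and $c\in K^\times$. It is transitive on paths of any given length.

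\smallskip\noindent{\it The pointed case.}
Here $\Spec H^0(X,\mathcal O)=\A^2/H$, where $H$ is a diagonal cyclic group acting freely away from the origin. Let $x,y$ be the coordinates on $\A^2$. Each inner ray gives a monomial valuation of slope $s=v(x)/v(y)$, and we let $s_+$ be the largest slope. Set $r_1=\lceil s_+\rceil$ if the corner on the divisor $x=0$ lies in $X$, and $r_1=\lfloor s_+\rfloor+1$ otherwise. Define $r_2$ by exchanging $x$ and $y$. If there are no inner rays, set $r_1=r_2=1$. Let $J_1,J_2\subset\A^2$ be the subschemes with ideals $(x,y^{r_1})$ and $(y,x^{r_2})$.

\smallskip
We call $\Sigma$ \emph{exceptional} if it is symmetric and one of the following holds.
\begin{enumerate}[\rm (a)]
\item Its convex hull is a half-plane, and $j_+-j_-\geq3$.
\item Its convex hull is pointed, $H$ is not a group of scalars of odd order, and $x/y^j$ is $H$-invariant for some $j$ with $2\leq j<r_1$.
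\end{enumerate}

\begin{theorem}\label{Th:surfaces}
Let $\Sigma$ be a fan in $\Z^2$. If $\Sigma$ is not exceptional, then every form of $X_\Sigma$ over every field of characteristic zero is toric. If $\Sigma$ is exceptional, then $X_\Sigma$ has a real form that is not toric.
\end{theorem}

Before proving this, we check that $J$, or the pair $J_1,J_2$, controls the automorphisms of $X$.

\begin{lemma}\label{L:marks}
Suppose that $X$ is neither $\P^1\times\A^1$ nor $\A^2$.
\begin{enumerate}[\rm (1)]
\item In the half-plane case, every semilinear automorphism of $X$ preserves $J$. Every element of $\Theta$ fixing $J$ pointwise is an automorphism of $X$.
\item In the pointed case, every semilinear automorphism of $X$ lifts to $\A^2$, and its lifts preserve $\{J_1,J_2\}$. Every automorphism of $\A^2$ that normalizes $H$ and preserves both $J_1$ and $J_2$ induces an automorphism of $X$.
\item A semilinear map of either kind that reverses $J$, or exchanges $J_1\neq J_2$, acts on $X$ if and only if $\Sigma$ is symmetric.
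\end{enumerate}
\end{lemma}

\begin{proof}
A normal surface that is proper over a given base is determined by the valuations of its prime divisors. So a map as in (1) or (2) acts on $X$ exactly when it permutes the valuations of the inner rays and permutes the deleted points.

In (1), the point $t=0$ is preserved, as it is the only point over which $X$ is not a $\P^1$-bundle. The path $J$ is the smallest edge path containing the inner valuations and, for those that are vertices, the edges given by the deleted points on their divisors. So $J$ is preserved. Conversely, each deleted point is the center of a valuation in $J$.

In (2), the image of the origin is preserved: it is singular, or else it is the only point over which $X\to\A^2$ is not an isomorphism. Lifts exist since $\A^2\smallsetminus\{0\}$ is simply connected, and they act on the normalization of $X$ in $K(x,y)$. A valuation of slope $s\geq1$, normalized by $v(y)=1$, determines the ideal $\{v\geq s\}=(x,y^{\lceil s\rceil})$. When $s$ is an integer, a corner on its divisor determines $(x,y^{s+1})$. The same holds with $x$ and $y$ exchanged, and $J_1,J_2$ are the largest subschemes obtained in these two ways. Conversely, an automorphism preserving $J_1$ and $J_2$ fixes all monomial valuations with slope in $[1/r_2,r_1]$. These include the inner valuations, and their centers include the deleted points.

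For (3), compose with the monomial reflection that has the same effect and with the standard Galois action, and apply (1) or (2).
\end{proof}

\subsection{Fans that are not exceptional}
Let $Y$ be a form of $X$. If the convex hull of $\Sigma$ is the plane, then $Y$ is toric by Proposition~\ref{P:constant}.

We will use that proposition for conic bundles over $\P^1_K$ whose fibers are smooth except over $0$ and $\infty$, where they may be pairs of lines. If the total space is smooth, it is the blow-up of a Hirzebruch surface in at most two points, in distinct fibers. These points lie on the union of two disjoint sections. So the surface is toric, with the fibers over $0$ and $\infty$ invariant. Note also that a conic over the function field of a curve has such a model at each place, given by a diagonal equation whose discriminant has valuation at most one.

\smallskip\noindent{\it Torus factors.}
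If $X=\G_m^2$, then $\calG$ normalizes the group of translations. If $X=\G_m\times\P^1$, then $Y$ is a smooth conic bundle over a form of $\G_m$, and we complete it as above. If $X=\G_m\times\A^1$, the units make $Y$ an $\A^1$-bundle over a form of $\G_m$. As the base is affine, $Y$ is a line bundle, which we complete to a form of a Hirzebruch surface. In each case $Y$ is toric.

\smallskip\noindent{\it The half-plane case.}
We may take $t$ to be defined over $k$. Every smooth conic bundle over $\A^1_k$ is a product $C\times\A^1$, by the theorem of Raghunathan and Ramanathan~\cite{RR}. This settles $X=\P^1\times\A^1$. Otherwise $\calG$ acts on $J$.

Suppose that $\calG$ fixes a vertex of $J$. The corresponding model descends to some $C\times\A^1$, and $J$ is given by at most two jets of sections, through distinct points of $C$. If the jets are constant, they are fixed by the product of a maximal $k$-torus of $\Aut(C)$ with the scaling of $t$. Then $Y$ is toric by Lemma~\ref{L:marks}.

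The jets are constant if $\calG$ reverses $J$, for then $\Sigma$ is symmetric and $J$ has length two. If $\calG$ does not reverse $J$, the jets are defined over $k$ and $C=\P^1_k$. They can then be made constant, since $\SL_2(k[t])\to\SL_2(k[t]/t^r)$ is surjective.

If $\calG$ fixes no vertex, then $\Sigma$ is symmetric and $J$ is a single edge. This edge is a conic bundle over $\A^1_k$ whose fiber at $0$ is a pair of lines. Complete it at $\infty$. By Proposition~\ref{P:constant}, a two-dimensional $k$-torus acts on it, preserving both fibers. Being connected, the torus fixes $J$, and so it acts on $Y$.

\smallskip\noindent{\it The pointed case.}
By~\cite{Ka} we may assume that $X\neq\A^2$. The lifts of $\calG$ to $\A^2$ form an extension $\widetilde\calG$ of $\calG$ by $H$, with finite orbits on $K[x,y]$. Consider the incidence graph of the planes $\langle x',y'\rangle$ and the lines $\langle x'\rangle$, where $(x',y')$ ranges over coordinate systems vanishing at the origin. It is a tree, by the theorem of Jung and van der Kulk~\cite{vdK}, so $\widetilde\calG$ fixes a vertex. If that vertex is $\langle x'\rangle$, averaging gives a stable complement to $x'K[x']$ in $Ky'\oplus x'K[x']$. Thus there is always a stable plane $U=\langle x',y'\rangle$.

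If $r_1=r_2=1$, the centralizer of $H$ in $\GL(U)$, taken modulo $H$, descends to a $k$-group of rank two acting on $Y$, and we are done. Otherwise choose the basis $x',y'$ so that the pair of axes is stable and tangent to the nonreduced $J_i$. Then
\[
 J_1\colon\ x'=P_1(y')\bmod (y')^{r_1}\,,\qquad J_2\colon\ y'=P_2(x')\bmod (x')^{r_2}\,,
\]
where $P_i$ is $H$-equivariant and has terms only in degrees $2\leq j<r_i$. If $P_1=P_2=0$, the diagonal torus modulo $H$ descends and acts on $Y$. It remains to reduce to this case.

If $\widetilde\calG$ preserves each axis, replace $x'$ by $x'-P_1(y')$ and then treat $y'$ likewise. If it exchanges the axes, then $\Sigma$ is symmetric. Since $\Sigma$ is not exceptional, either $P_1=P_2=0$ or $H$ is a group of scalars of odd order.

In the latter case, $\P(U)$ descends to a conic with a line bundle of odd degree $|H|$, which is therefore $\P^1_k$. The terms of lowest degree $j$ in $P_1\partial_{x'}+P_2\partial_{y'}$ form an invariant divergence-free vector field. Divergence-free fields of degree $j$ correspond to binary forms of degree $j+1$, with shears corresponding to powers of linear forms. So our field is a sum of invariant shear fields attached to $k$-points of the conic. Composing their flows removes the terms of degree $j$, and we finish by induction on $j$.

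\subsection{Exceptional fans}
Now let $k=\R$. We use that the real points of a torus are Zariski dense.

\smallskip\noindent{\it Case} (a).
We may assume that $J=[-r,r]$ with $r\geq2$, or that $J=[-r,r+1]$ with $r\geq1$. Set
\[
 \sigma(z,t)=(-1/\bar z,\ \bar t)\qquad\text{or}\qquad \sigma(z,t)=(\bar t/\bar z,\ \bar t)\,,
\]
respectively. Let $J'$ be a $\sigma$-stable path with the same length and midpoint as $J$, which leaves the vertex $0$ along the section $z=t$ in the first case and $z=1$ in the second. An element of $\Theta$ takes $J$ to $J'$. By Lemma~\ref{L:marks}, $\sigma$ is a real structure on the corresponding copy of $X$.

Suppose that a two-dimensional real torus acts faithfully on this form. It acts through $\Theta$ and fixes $J'$ pointwise. On the tree at $t=\infty$, the involution $\sigma$ has a unique fixed point, which the torus must also fix. In the first case this is the standard vertex. In the second it is the midpoint of the edge leaving that vertex in the direction $z=\infty$.

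So the torus fixes the standard vertices at both $0$ and $\infty$, and is a maximal torus of $\PGL_2\times\G_m$. In the first case, it contains the scaling of $t$, which moves the section $z=t$ modulo $t^2$. In the second, a one-dimensional torus of $\PGL_2$ fixes $z=0,1,\infty$. Both are impossible.

\smallskip\noindent{\it Case} (b).
Set $\sigma(x,y)=(\bar y,\varepsilon\bar x)$, where $\varepsilon=-1$ if $H$ consists of scalars and $\varepsilon=1$ otherwise. Then $\sigma$ normalizes $H$ and $\sigma^2\in H$. The group $\widetilde\calG=\langle H,\sigma\rangle$ preserves no line in $\langle x,y\rangle$, so this plane is its only fixed vertex in the tree. Hence every automorphism of $\A^2$ that fixes the origin and normalizes $\widetilde\calG$ is linear.

With $j$ as in (b), let $J_1'$ be the subscheme $x=y^j$ modulo $y^{r_1}$, and $J_2'=\sigma(J_1')$. Two complex shears commuting with $H$ take $J_1',J_2'$ to $J_1,J_2$. By Lemma~\ref{L:marks}, $\sigma$ induces a real structure on the corresponding copy of $X$. A two-dimensional real torus acting faithfully on this form would lift to a linear torus preserving $J_1'$ and $J_2'$. It would preserve their tangent lines, and so be the diagonal torus. But that torus does not preserve $J_1'$. This completes the proof of Theorem~\ref{Th:surfaces}.
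\hfill\qed

\end{document}
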